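\documentclass[english]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{stmt}{}[section]
\newenvironment{lemma}{\begin{stmt}{\bf Lemma.}}{\end{stmt}}
\newenvironment{theorem}{\begin{stmt}{\bf Theorem.}}{\end{stmt}}
\newenvironment{proposition}{\begin{stmt}{\bf Proposition.}}{\end{stmt}}
\newenvironment{corollary}{\begin{stmt}{\bf Corollary.}}{\end{stmt}}
\newenvironment{definition}{\begin{stmt}{\bf Definition.}}{\end{stmt}}
\newenvironment{question}{\begin{stmt}{\bf Question.}}{\end{stmt}}
\newenvironment{remarks}{\begin{stmt}{\bf Remarks.}\rm}{\end{stmt}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sZ}{\mathcal{Z}}
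\newcommand{\upX}{\tilde{X}}
\newcommand{\upZ}{\tilde{Z}}
\newcommand{\upF}{\tilde{F}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\supp}{\operatorname{Supp}}

\title[K\"ahler manifolds with homologically finite universal cover]{Compact K\"ahler manifolds with amenable fundamental group and homologically finite universal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q30, 32J27, 32Q55, 20F65}
\keywords{universal cover, Iitaka's conjecture, amenable group, $L^2$-cohomology}

\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold whose universal cover has finite Betti numbers. We prove that if the fundamental group is amenable, it is almost abelian. This applies whenever the universal cover carries no non-constant bounded plurisubharmonic function, and yields a form of the conjectures of Iitaka and Claudon--H\"oring in which no compactification appears.
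\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the following question.

\begin{question}
Let $X$ be a compact K\"ahler manifold. Which properties of the universal cover $\upX$ force the group $\pi_1(X)$ to be almost abelian?
\end{question}

Iitaka conjectured that $\upX \simeq \C^{\dim X}$ is such a property. Following their work with Koll\'ar on the algebraic case \cite{CHK13}, Claudon and H\"oring \cite{CH13} conjectured that it is enough for $\upX$ to be compactifiable, and showed that a minimal counterexample would be special in the sense of Campana. The recent proof of Campana's abelianity conjecture therefore gives:

\begin{theorem} \label{thmknown} \cite{CH13, OAI26}
If $\upX$ is Zariski open in a compact complex manifold, then $\pi_1(X)$ is almost abelian.
\end{theorem}

The compactification is essential for this proof, which goes through the extension theorem of Kobayashi--Ochiai. Yet it leaves two simple traces on $\upX$ itself. The Betti numbers of $\upX$ are finite, and $\upX$ is \emph{parabolic}: every bounded plurisubharmonic function on it is constant. We prove that these two properties suffice. The second one is only used to see that the group is amenable, so our main result has purely topological hypotheses.

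\begin{theorem} \label{thmmain}
Let $X$ be a compact K\"ahler manifold such that $H_*(\upX, \Q)$ has finite dimension. If $\pi_1(X)$ is amenable, then it is almost abelian.
\end{theorem}

\begin{theorem} \label{thmparabolic}
Let $X$ be a compact K\"ahler manifold such that $H_*(\upX, \Q)$ has finite dimension. If $\upX$ is parabolic, then $\pi_1(X)$ is almost abelian.
\end{theorem}

The group is not supposed to be linear, residually finite or elementary amenable, and $X$ need not be special. None of the hypotheses of Theorem \ref{thmmain} can be omitted (cf.\ Remarks \ref{remfinal}). The finiteness assumption holds for example if $\upX$ is definable in some o-minimal structure, or if all the homotopy groups of $X$ are finitely generated. Theorem \ref{thmparabolic} contains Theorem \ref{thmknown}, and its proof does not use the abelianity theorem. In the aspherical case we obtain a topological version of Iitaka's conjecture.

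\begin{corollary} \label{coraspherical}
An aspherical compact K\"ahler manifold with amenable fundamental group is a finite \'etale quotient of a torus. In particular $\C^n$ is the only contractible parabolic manifold of dimension $n$ that covers a compact K\"ahler manifold.
\end{corollary}

For almost solvable groups this corollary is known, see Baues and Cort\'es \cite{BC06}, and Delzant proved that every solvable K\"ahler group is almost nilpotent \cite{Dlz10}. These results rest on the structure of solvable groups. A general amenable group has no such structure, and may have no infinite linear quotient at all. We use $L^2$-cohomology instead. The main step is the following statement, which makes no assumption on $\upX$.

\begin{theorem} \label{thmfibre}
Let $X$ be a compact K\"ahler manifold with amenable fundamental group. After replacing $X$ by a finite \'etale cover, the preimage in $\upX$ of a general fibre of the Albanese map carries a non-zero $L^2$ harmonic form.
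\end{theorem}

We construct this form by induction. If the fibre has infinite group, its universal cover has an equivariant holomorphic map to a Hilbert space. Composing it with a Gaussian linear form gives a random holomorphic function. We show that with positive probability this function is critical and transversally non-degenerate along the lift of a smaller compact manifold, and that the $L^2$-cohomology of such a critical manifold cannot be cancelled. Theorem \ref{thmmain} then follows from a version with von Neumann coefficients of results of Koll\'ar--Pardon \cite{KP12} and Liu--Maxim--Wang \cite{LMW21} on maps to tori.

Two preparatory steps, Lemmas \ref{lemfibration} and \ref{lemfab}, have close counterparts in \cite{OAI26}, where Hilbert-valued tensors serve to produce a fibration of general type.

\section{Notation and basic results}

Manifolds are connected, and a general fibre of a map is the fibre over a general point of its image.

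A finitely generated group is \emph{FAb} if no subgroup of finite index maps onto $\Z$. By the Tits alternative, every finite-dimensional linear representation of an amenable FAb group over $\R$ or $\C$ has finite image.

Let $Z$ be a compact K\"ahler manifold and $\Delta$ a quotient of $\pi_1(Z)$. We will use the \emph{$\Delta$-reduction} of Campana and Koll\'ar \cite{Cam94, Kol93}. It is an almost holomorphic fibration such that the fundamental group of a general fibre has finite image in $\Delta$. It contracts every subvariety through a very general point whose normalisation has this property.

\subsection{$L^2$-acyclic manifolds}

\begin{definition}
Let $Z$ be a compact manifold and $\pi_1(Z) \rightarrow \Gamma$ a homomorphism with image $K$. We say that $Z$ is $L^2$-acyclic if the Galois cover $\upZ \rightarrow Z$ with group $K$ carries no non-zero $L^2$ harmonic form.
\end{definition}

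If $K$ is finite, $Z$ is not $L^2$-acyclic. Let $\sU$ be the algebra of operators affiliated with the von Neumann algebra $\sN(\Gamma)$. We recall the following facts from \cite[Ch.6 and 8]{Lu02}. The finitely generated projective $\sU$-modules form an abelian subcategory which is stable under extensions. Every $\sU$-module has a dimension in $[0, \infty]$. It is additive in exact sequences, and positive for a non-zero projective module.

We also denote by $\sU$ the local system of right $\sU$-modules on $Z$ defined by left multiplication. The dimensions of the modules $H^k(Z, \sU)$ are the $L^2$-Betti numbers of $\upZ$. Hence $Z$ is $L^2$-acyclic if and only if $H^*(Z, \sU)=0$, which is a topological condition.

\begin{lemma} \label{lemamenable}
Let $X$ be a compact complex manifold such that $H_*(\upX, \Q)$ has finite dimension. Let $K$ be an infinite amenable subgroup of $\Gamma=\pi_1(X)$. Then $H^*_c(\upX/K, \sU)$ has dimension zero.
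\end{lemma}

\begin{proof}
By Poincar\'e duality we can consider $H_*(\upX/K, \sU)$. It is computed by a spectral sequence with terms $\operatorname{Tor}_p^{\C K}(W, \sU)$, where $W=H_q(\upX, \C)$. Induction from $\sN(K)$ to $\sU$ is exact and preserves the dimension \cite[Thm.6.29, 8.22, 8.29]{Lu02}, so we can replace $\sU$ by $\sN(K)$. For $p>0$ the terms have dimension zero since $K$ is amenable \cite[Thm.6.37]{Lu02}.

The finitely generated module $W \otimes_{\C K} \sN(K)$ has no non-zero morphism to $\sN(K)$, because $\ell^2(K)$ has no non-zero invariant subspace of finite dimension. Thus it has dimension zero as well \cite[Thm.6.7]{Lu02}.
\end{proof}

\subsection{Constructible complexes on tori}

We call a bounded complex of sheaves of $\sU$-modules on a complex manifold \emph{constructible} if its cohomology sheaves are locally constant along the strata of an analytic stratification and have finitely generated projective stalks. This class is stable under restriction, proper direct image and perverse truncation. These operations commute with forgetting the $\sU$-module structure, so the results of \cite{KS90} on weakly $\C$-constructible complexes apply.

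Over a field, the next statement is the non-vanishing of the Mellin transform, cf.\ \cite{LMW21}.

\begin{proposition} \label{propmellin}
Let $A=V/\Lambda$ be a complex torus with universal cover $p: V \rightarrow A$, and let $\sP$ be a constructible complex on $A$. If $H^*_c(V, p^* \sP)$ has dimension zero, then $\sP=0$.
\end{proposition}

We start with the case of a torus without non-trivial subtori.

\begin{lemma} \label{lemsimple}
Let $\sQ$ be a constructible complex on a simple torus $S$. Suppose that $H^*(S, \sQ \otimes L)=0$ for every complex local system $L$ of rank one. Then the cohomology sheaves of $\sQ$ are locally constant.
\end{lemma}

\begin{proof}
Let $P^j$ be the perverse cohomology sheaves of $\sQ$. Their microsupports are finite unions of conormal varieties $T^*_W S \subset S \times H^0(S, \Omega^1_S)$ \cite[Thm.8.5.5]{KS90}. We have to show that only $W=S$ occurs.

For $W \neq S$ the projection $T^*_W S \rightarrow H^0(S, \Omega^1_S)$ is finite over every $\theta \neq 0$. Indeed the Liouville form vanishes on every subvariety of $T^*_W S$. So a fibre of positive dimension would give a subvariety of $S$ on which $\theta$ vanishes, which is impossible since this subvariety generates $S$. The projection is proper and both spaces have the same dimension, hence it is onto.

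The forms $\theta$ such that $\operatorname{Re} \theta$ has integral periods are Zariski dense. Thus we can choose $\theta$ with $\operatorname{Re} \theta=dt$, where $t: S \rightarrow \R/\Z$ is a surjective homomorphism with connected fibres, such that the graph of $\theta$ meets the microsupports transversally and only at general points. By \cite[Thm.10.3.12]{KS90} the Morse group $R\Gamma_{\{t \geq t(x)\}}(P^j)_x$ is then concentrated in degree zero. It is non-zero exactly when $(x, \theta)$ lies in the microsupport of $P^j$. Let $\mu$ be the sum over $x \in S$ and $j$ of the dimensions of these groups. It is enough to prove that $\mu=0$.

Lift $t$ to a proper real function on the infinite cyclic cover of $S$, and choose a level $T=\{t=c\}$ on which all the Morse groups vanish. By the Morse lemma \cite[Prop.5.4.17]{KS90} the cohomology $H^*_c(\{c<t \leq c+N\}, P^j)$ is a successive extension of Morse groups, so it is concentrated in degree zero. Hence the spectral sequence of the perverse filtration degenerates, and for every integer $N>0$ we have
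$$
\dim H^*_c(\{c<t \leq c+N\}, \sQ) = N \mu.
$$
The set $\{c<t<c+N\}$ is the complement of a copy of $T$ in the cyclic cover $S_N \rightarrow S$ of degree $N$, and $H^*(S_N, \sQ)=0$ by hypothesis. Therefore $N \mu \leq 2 \dim H^*(T, \sQ)$ for all $N$, and $\mu=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propmellin}]
We argue by induction on $\dim A$, the case of a point being clear. Let $S=V_S/\Lambda_S$ be a minimal non-zero subtorus and $q: A \rightarrow A/S$ the quotient.

Let $L$ be a local system of rank one on $A$. The compactly supported cohomology of $Rq_*(\sP \otimes L)$ on $V/V_S$ is that of $\sP \otimes L$ on $V/\Lambda_S$. A spectral sequence computes it from the homology of the free abelian group $\Lambda_S$ with values in $H^*_c(V, p^* \sP)$, so it has dimension zero. By induction $Rq_*(\sP \otimes L)=0$. Every local system of rank one on $S$ extends to $A$, so by Lemma \ref{lemsimple} the cohomology sheaves of $\sP$ are locally constant on the fibres of $q$.

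By \cite[Prop.2.7.8]{KS90} the complex $p^* \sP$ is thus the pull-back of a complex $\sP'$ on $V/V_S$, and $H^*_c(V/V_S, \sP')$ has dimension zero. Since $\sP'$ is the restriction of $p^* \sP$ to a complex complement of $V_S$, it is constructible. Choose a homomorphism of real Lie groups $\sigma: A/S \rightarrow A$ that splits $q$. Then $\sP'$ is also the lift of $\sigma^* \sP$ to $V/V_S$. The induction hypothesis gives $\sigma^* \sP=0$, hence $\sP=0$.
\end{proof}

\subsection{Holomorphic maps to Hilbert spaces} \label{subhilbert}

In this subsection and the next one, $Z$ is a compact K\"ahler manifold of dimension $m$, and $K$ is an \emph{infinite amenable FAb} quotient of $\pi_1(Z)$. We denote by $\upZ$ the Galois cover with group $K$, and by $\hat Z$ the universal cover.

The group $K$ does not have property (T). By a theorem of Mok \cite{Mok95} and Korevaar--Schoen \cite{KoS97}, it acts by affine isometries on a separable real Hilbert space $H$ with a non-constant equivariant harmonic map $\Psi: \upZ \rightarrow H$. If a finite-dimensional subspace is invariant under the linear action, the projection of $\Psi$ to it is equivariant under a finite group, hence constant. So we can suppose that
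\begin{equation} \label{eqmixing}
\text{$H$ has no non-zero $K$-invariant linear subspace of finite dimension.}
\end{equation}
By the K\"ahler identities for flat unitary bundles, the form $\partial \Psi$ is closed. Thus $\Psi$ is the real part of a holomorphic map
$$
\Phi: \hat Z \rightarrow H_\C .
$$
It is equivariant for an affine isometric action of $\pi_1(Z)$ whose linear part factors through $K$. The form $d\Phi$ is defined on $\upZ$, and the closed semipositive form $\omega_\Phi=dd^c \|\Phi\|^2$ is defined on $Z$. Let $r \geq 1$ be the generic rank of $\Phi$, and $Z^0 \subset Z$ the Zariski open set where it is attained.

\begin{lemma} \label{lemfibration}
There is an almost holomorphic fibration $f: Z \dashrightarrow B$ with $\dim B=r$ such that $\Phi$ is locally constant on the preimage of a general fibre.
\end{lemma}

The same scheme of proof is used in \cite{OAI26} for maps to projective Hilbert spaces.

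\begin{proof}
For $x \in \hat Z$ over $Z^0$, the image of the germ $(\hat Z, x)$ is a germ of $r$-dimensional submanifold of $H_\C$. These germs form a connected complex manifold $\Sigma$, which is Hausdorff by the identity theorem and is immersed in $H_\C$. For the induced metric, $\operatorname{Isom}(\Sigma)$ is a Lie group acting properly. Let $\Delta$ be the image of $\pi_1(Z)$ in this group and $G$ its closure. By passing to the limit, every element of $G$ is induced by a unique complex affine isometry of the closed affine span of $\Phi(\hat Z)$.

{\em 1st step. The identity component $G^0$ is trivial.}
The translations in $G$ form a closed normal subgroup. Its identity component is a finite-dimensional $K$-invariant real subspace of $H_\C$, so it is zero by \eqref{eqmixing}. Hence this subgroup is discrete and commutes with $G^0$. The kernel of $\pi_1(Z) \rightarrow K$ acts by translations, so the adjoint action of $\pi_1(Z)$ on the Lie algebra of $G$ factors through $K$. Thus it has finite image, and a subgroup of finite index in $\pi_1(Z)$ commutes with $G^0$.

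For $g \in G^0$ the plurisubharmonic function $\|g \Phi-\Phi\|^2$ therefore descends to a finite cover of $Z$. It is constant, so the holomorphic map $g \Phi-\Phi$ is constant and $g$ is a translation. This proves that $G^0$ is trivial.

{\em 2nd step. The fibration.}
By the first step $\Delta$ acts properly discontinuously on $\Sigma$, and we have a holomorphic map $Z^0 \rightarrow \Sigma/\Delta$. If $\kappa$ is a K\"ahler form, the integral $\int_{Z} \omega_\Phi^r \wedge \kappa^{m-r}$ is finite. By Fubini's theorem almost every fibre has finite volume, so its closure in $Z$ is analytic by Bishop's theorem. The fundamental group of a component of such a fibre fixes a point of $\Sigma$, so it has finite image in $\Delta$. Hence the general fibre of the $\Delta$-reduction $f$ has dimension at least $m-r$.

Conversely $\Phi$ is single-valued, hence constant, on a finite cover of a general fibre of $f$. So this fibre has dimension exactly $m-r$.
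\end{proof}

Let $U \subset B$ be a small ball around a general point. Then $f^{-1}(U) \rightarrow U$ is a proper submersion. On a fixed component of the preimage of $f^{-1}(U)$ in $\hat Z$ we have $\Phi=\varphi \circ f$, where $\varphi: U \rightarrow H_\C$ is an embedding.

For subvarieties of tori, a degenerate Gauss map comes from a subtorus \cite{GH79}. We need an analogue in infinite dimension.

\begin{proposition} \label{propmorse}
There is a continuous linear form $\xi_0$ on $H_\C$ such that the function $\xi_0 \circ \varphi$ has a non-degenerate critical point in $U$.
\end{proposition}

\begin{proof}
We say that a point $x \in Z^0$ \emph{carries a $k$-plane} if the germ $\Phi(\hat Z, x)$ contains the germ of a $k$-dimensional affine subspace through $\Phi(x)$. If we write $\Phi(\hat Z, x)$ as a graph over its tangent space, this means that all the Taylor terms of degree at least two vanish on some subspace of dimension $k$. In particular the condition is closed.

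{\em 1st step. It is enough to find a point of $Z^0$ over $U$ that carries no line.}
Let $b \in U$ be the image of such a point. The space of directions at $b$ is compact. So there is a linear projection $\ell: H_\C \rightarrow \C^N$ such that $\ell \circ \varphi$ embeds a neighbourhood of $b$ as a submanifold containing no germ of line. By biduality, a general tangent hyperplane of a submanifold of $\C^N$ is tangent along an open part of an affine subspace, whose dimension is the corank of the Hessian \cite[\S 3]{GH79}. Thus this corank is zero, and we obtain $\xi_0$.

We now argue by contradiction. Let $k \geq 1$ be the largest integer such that all the points of some non-empty open subset of $Z^0$ carry a $k$-plane.

{\em 2nd step. The space of $k$-planes.}
Consider the subspaces $P \subset T_xZ$ of dimension $k+m-r$, with $x \in Z^0$, such that $P \supset \ker d\Phi$ and the germ of $\Phi(x)+d\Phi(P)$ lies in $\Phi(\hat Z, x)$. Near any point of $Z$ we can compute the Taylor terms above with respect to $r$ generically independent coordinates of $\Phi$. They are meromorphic, with poles along a Jacobian divisor. So our set of subspaces has analytic closure in the Grassmann bundle of $T_Z$.

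Let $\sZ$ be a K\"ahler desingularisation of a component of this closure that dominates $Z$. On its universal cover we have the map $\Phi$, and the map $v: P \mapsto d\Phi(P)$ to the Grassmannian of $k$-planes in $H_\C$. After principalising the ideal generated by the coefficients of $\bigwedge^k d\Phi|_P$, we can suppose that $v$ is holomorphic. The pull-back $\eta$ of the Fubini--Study form is then a smooth closed semipositive form on $\sZ$.

Let $p$ and $p+q$ be the generic ranks of $v$ and of $(\Phi, v)$. On a dense Zariski open set $\sZ^* \subset \sZ$, the local images of $(\Phi, v)$ are manifolds $\sS$ of dimension $p+q$. They are locally invariant under $(y, v) \mapsto (y+e, v)$ for $e \in v$, since nearby points of a plane carry the same plane. Hence the fibre of $\sS$ over $v$ is a $q$-dimensional submanifold $C_v \subset H_\C$ which is locally invariant under translation by $v$.

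{\em 3rd step. A convex function.}
Let $(\dot y, \dot v)$ be a tangent vector of $\sS$ at $(y, v)$, where $\dot v \in \operatorname{Hom}(v, H_\C/v)$. The class of $\dot y$ in $H_\C/T_y C_v$ depends only on $\dot v$, and we denote it by $a(\dot v)$. The squared Hilbert--Schmidt norm $g=\|a\|^2$ is invariant under isometries of $H_\C$, so it is a smooth function on $\sZ^*$. If we replace $y$ by $y+e$ with $e \in v$, then $T_y C_v$ does not change and
\begin{equation} \label{eqaffine}
a(\dot v) \quad \text{becomes} \quad a(\dot v)+\dot v(e).
\end{equation}
Thus $g$ is convex along the $k$-planes. Let $\nabla g \in v$ be its gradient along the planes, and set $\zeta=\nabla g/(1+|\nabla g|^2)^{1/2}$. The divergence of $\zeta$ along the planes is non-negative, and it is positive wherever the Hessian of $g$ is not zero.

The volume form $\omega_\Phi^q \wedge \eta^p$ on $\sS$ is locally the product of the Lebesgue measure on the planes and a transverse measure. So the $1$-form $\sigma=\iota_\zeta \omega_\Phi$ satisfies
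$$
q \, d\sigma \wedge \omega_\Phi^{q-1} \wedge \eta^p = (\operatorname{div} \zeta) \, \omega_\Phi^q \wedge \eta^p .
$$
The form $\sigma$ is globally defined on $\sZ^*$, and it is bounded since $|\zeta| \leq 1$. Choose cut-off functions $\chi_j \rightarrow 1$ with compact support in $\sZ^*$ such that $d\chi_j \rightarrow 0$ in $L^1$. Multiply the identity by $\chi_j \kappa^{\dim \sZ-p-q}$, where $\kappa$ is a K\"ahler form on $\sZ$, and integrate. Stokes' formula gives $\operatorname{div} \zeta=0$.

{\em 4th step. Conclusion.}
The Hessian of $g$ vanishes, so by \eqref{eqaffine} we have $\dot v(e) \in T_y C_v$ for all $e$ and $\dot v$. Let $v'$ be the subspace spanned by $v$ and the vectors $\dot v(e)$. It does not depend on $y \in C_v$ and it is everywhere tangent to $C_v$. Hence $C_v$ contains the germ of $y+v'$. By the maximality of $k$ we have $v'=v$, which means that the map $v$ is constant. Its value is invariant under the image of $\pi_1(\sZ)$, which has finite index in $K$. This contradicts \eqref{eqmixing}.
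\end{proof}

\subsection{Critical manifolds and $L^2$-cohomology}

We keep the notation of Section \ref{subhilbert}.

\begin{proposition} \label{propcritical}
If $Z$ is $L^2$-acyclic with respect to $K$, then so is the general fibre $F$ of $f$.
\end{proposition}

The Koszul complex of a holomorphic $1$-form is exact away from its zeros, a fact that also underlies generic vanishing \cite{GL87}. We combine it with the twisted de Rham complex and the method of stationary phase. Since no suitable form exists on $Z$, we work with a random form on $\upZ$.

\begin{proof}
Fix the component of the preimage of $f^{-1}(U)$ in $\upZ$ on which $d\Phi=f^* d\varphi$. A smooth trivialisation of $f$ identifies it with $U \times \upF$. Suppose that $\upF$ carries a non-zero $L^2$ harmonic form $a$. The Galois group of $\upF$ is amenable, so the de Rham class of $a$ is not zero \cite[Lemma 3.1]{CG86}. Choose a smooth compact cycle $c \subset \upF$ with $\int_c a \neq 0$.

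{\em 1st step. The random form.}
Let $\Omega$ be the Gaussian probability space of $H_\C$, with its measure preserving action of $K$. It carries an equivariant complex linear map $H_\C \rightarrow L^2(\Omega)$, the standard Gaussian linear form $\xi$. Then $\theta=\xi(d\Phi)$ is almost surely a closed holomorphic $1$-form on $\upZ$. It is invariant under the diagonal action of $K$ on $\upZ \times \Omega$.

The support of the law of $\xi \circ \varphi$ in $\mathcal O(U)$ contains the function $\xi_0 \circ \varphi$ of Proposition \ref{propmorse}. After shrinking $U$, we thus find a ball $U' \Subset U$ and an event $\Omega_0 \subset \Omega$ of positive probability on which the following holds. The function $\xi \circ \varphi$ has a single critical point in $U$, which is non-degenerate and lies in $U'$. Its derivatives are uniformly bounded on $U$, and its gradient is uniformly bounded below on $U \setminus U'$.

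Let $\sW$ be the space of random forms on $\upZ$ all of whose derivatives are in $L^2(\upZ \times \Omega)$. The algebra $L^\infty(\Omega)$ and the diagonal action of $K$ generate the finite von Neumann algebra $\sN=L^\infty(\Omega) \rtimes K$. It acts on $\sW$, and it commutes with $\partial$, $\dbar$ and the closed operator $\theta \wedge$.

{\em 2nd step. Let $w \in \sW$ and $\varepsilon>0$. Each of the following properties holds for some projection $e \in \sN$ of trace at least $1-\varepsilon$:}
\begin{enumerate}
\item[(a)] $\theta \wedge ew \in \sW$;
\item[(b)] {\em if $\dbar w=0$, then $ew \in \dbar \sW$.}
\end{enumerate}

For (a) we use a partition of unity on $Z$ and Fourier series in charts. Then $w$ is given by a rapidly decreasing sequence $(w_l)_{l \geq 1}$ in $L^2(\sN)$, on which $\sN$ acts from the left. The form $\theta$ is given by a rapidly decreasing sequence $(\theta_l)$ in $L^2(\Omega) \subset L^2(\sN)$, acting from the right. By Chebyshev's inequality there are projections $e_l$ of trace at least $1-\varepsilon/(2l^2)$ such that $e_l w_l$ has operator norm at most $(2/\varepsilon)^{1/2} \, l \, \|w_l\|_2$. Let $e$ be the infimum of the $e_l$. Then the norms $\|e w_l \theta_{l'}\|_2$ decrease rapidly in $l$ and $l'$, which proves (a).

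For (b) let $E_\lambda$ be the spectral projection for $[0, \lambda]$ of the Dolbeault Laplacian $\Box$ on $\upZ$. Its $K$-trace is finite. It tends to zero with $\lambda$, since $Z$ is K\"ahler and $L^2$-acyclic. For small $\lambda$ the Hilbert $\sN$-module generated by $E_\lambda w$ thus has dimension at most $\varepsilon$. This dimension is the trace of the support projection $1-e$ of the vector $E_\lambda w$. We have $E_\lambda(ew)=0$, so $\dbar^* \Box^{-1}(ew)$ lies in $\sW$ and is a primitive of $ew$.

{\em 3rd step. Every cocycle is a limit of coboundaries.}
Let $\hbar$ be a variable, and let $\hbar^P$ be the multiplication by $\hbar^p$ on forms of type $(p,q)$. On forms that are polynomial in $\hbar$, taken modulo $\hbar^{m+1}$, consider the operator
$$
D = \dbar + \theta \wedge {} + \hbar \, \partial = \hbar^P (d+\hbar^{-1} \theta \wedge) \hbar^{-P}.
$$
It satisfies $D^2=0$. Let $u$ be a form of pure total degree with coefficients in $\sW$ such that $Du=0$. Then $\theta \wedge u$ has coefficients in $\sW$, so $D(xu)=0$ for all $x \in \sN$.

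Write $u=\sum \hbar^j u_{j,p}$, where $u_{j,p}$ has holomorphic degree $p$, and order the pairs $(j,p)$ lexicographically. The first non-zero component $u_{j,p}$ is $\dbar$-closed. By the second step, after multiplying $u$ by two projections of large trace we have $u_{j,p}=\dbar w$, where $w$ has holomorphic degree $p$ and both $w$ and $\theta \wedge w$ lie in $\sW$. Subtracting $D(\hbar^j w)$ removes this component and only changes later ones.

After at most $(m+1)^2$ such steps we obtain $xu=Dv$, where $v$ has coefficients in $\sW$ and $x$ is a product of at most $2(m+1)^2$ projections of trace at least $1-\varepsilon$. When $\varepsilon \rightarrow 0$ we have $xu \rightarrow u$ in $\sW$. Passing to a subsequence, we see that almost surely $u$ is a limit in $C^\infty_{\mathrm{loc}}(\upZ)$ of $D$-exact smooth forms.

{\em 4th step. A cocycle supported near the critical fibre.}
Let $z_1, \dots, z_r$ be coordinates on $U$. On $U \times \upF$ the form $dz \wedge a=dz_1 \wedge \dots \wedge dz_r \wedge a$ is closed and is killed by $\theta \wedge$. So $u_0=\hbar^P(dz \wedge a)$ satisfies $Du_0=0$.

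On the event $\Omega_0$ and over $U \setminus U'$, let $\iota$ be the contraction with the $(1,0)$-vector field of minimal norm on which $\theta$ takes the value $1$. Then
$$
D \iota+\iota D=1+R, \qquad R=(\dbar \iota+\iota \dbar)+\hbar \, (\partial \iota+\iota \partial).
$$
The first term of $R$ lowers the holomorphic degree. The second one preserves it and is divisible by $\hbar$. So $R$ is nilpotent modulo $\hbar^{m+1}$. Since $R$ commutes with $D$, the differential operator $J=\iota (1+R)^{-1}$ satisfies $DJ+JD=1$.

Choose a smooth function $\chi$ with compact support in $U$ that equals $1$ near the closure of $U'$, and set
$$
u=\mathbf{1}_{\Omega_0} \cdot \bigl(u_0-D((1-\chi) J u_0)\bigr).
$$
This form vanishes outside $\supp \chi \times \upF$, and we extend it by zero to $\upZ$. It satisfies $Du=0$. Its coefficients are in $\sW$, because all the derivatives of $a$ are square integrable. On $\Omega_0$ it is equal to $u_0$ over $U'$.

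{\em 5th step. Stationary phase.}
Fix a point of $\Omega_0$ at which the conclusion of the third step holds for $u$. By the Morse lemma there are holomorphic coordinates $y$ centred at the critical point such that $\theta=dh$ with $h=-\sum y_i^2$. Let $\rho$ be a smooth function on the real slice $\R^r$ that equals $1$ near $0$ and has small support. For $\hbar>0$ and a smooth form $\beta$ that is polynomial in $\hbar$, set
$$
I(\beta)=\int_{\R^r \times c} \rho \, e^{h/\hbar} \, \hbar^{-P} \beta .
$$
This integral has an asymptotic expansion as $\hbar \rightarrow 0$. Let $I_0(\beta)$ be the coefficient of $\hbar^{r/2}$. It depends only on $\beta$ modulo $\hbar^{m+1}$. It is a distribution in the coefficients of $\beta$, so it is continuous for the $C^\infty_{\mathrm{loc}}$ topology.

We have $e^{h/\hbar} \hbar^{-P} Dv=d(e^{h/\hbar} \hbar^{-P} v)$, and $h<0$ on the support of $d\rho$. By Stokes' formula $I(Dv)$ is exponentially small, so $I_0(Dv)=0$. The third step now gives $I_0(u)=0$. On the other hand
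$$
I_0(u)=I_0(u_0)=\pi^{r/2} \det \Bigl(\frac{\partial z}{\partial y}(0)\Bigr) \int_c a \neq 0,
$$
a contradiction.
\end{proof}

\subsection{Parabolic covers}

The following argument is a variant of Demailly's concentration of mass in the Monge--Amp\`ere equation \cite{Dem93}.

\begin{lemma} \label{lemparabolic}
Let $(X, \omega)$ be a compact K\"ahler manifold of dimension $n$. If $\upX$ is parabolic, then $\Gamma=\pi_1(X)$ is amenable.
\end{lemma}

\begin{proof}
We can suppose that $\Gamma$ is infinite. Let $B \Subset \upX$ be an open set whose translates cover $\upX$. Let $0 \leq \chi \leq 1$ be a smooth function with compact support that equals $1$ near $\overline B$. Choose a smooth exhaustion $\rho$ with bounded first and second derivatives such that $e^{-\rho}$ is integrable. Then $\pm dd^c e^{-\rho} \leq C_0 e^{-\rho} \omega$ for some $C_0$, and we set $\lambda=2nC_0$.

{\em 1st step. For large $T$ there is an $\omega$-plurisubharmonic function $w \leq 0$ such that $w \leq -T/2$ on $B$ and $\operatorname{Vol}\{w \leq -1\} \leq C T^n$, with $C$ independent of $T$.}

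By Cheng and Yau \cite[Thm.4.4]{CY80} the equation
$$
\omega_w^n=e^{\lambda(w+T\chi)} \omega^n, \qquad \omega_w=\omega+dd^c w>0,
$$
has a solution on $\upX$ that is bounded with all its derivatives. The generalised maximum principle gives $-T \leq w \leq 0$. A limit of translates of $w$ going to infinity solves the equation with $\chi=0$, so it is zero. Thus $w$ tends to $0$ at infinity.

On $\{\rho \geq R\}$ the function $w'=-e^{R-\rho}/(2C_0)$ satisfies
$$
\omega_{w'}^n \geq (1-C_0|w'|)^n \omega^n \geq e^{\lambda w'} \omega^n .
$$
For large $R$ the maximum principle gives $w \geq w'$ on this set. So $w$ is integrable, and integration by parts yields $\int_{\upX} (\omega_w^n-\omega^n)=0$. With the Chern--Levine--Nirenberg inequality we obtain
$$
\int_{\upX \setminus \supp \chi} (1-e^{\lambda w}) \, \omega^n \leq \int_{\supp \chi} e^{\lambda(w+T\chi)} \omega^n = \int_{\supp \chi} \omega_w^n \leq C T^n.
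$$
This gives the volume bound. By the mean value inequality it also gives $w \leq -T+C \log T$ on $B$.

{\em 2nd step. For every finite set $E \subset \Gamma$ there is $\tau \geq 1$ with the following property: if $u \leq 0$ is $\omega$-plurisubharmonic and $u \leq -t$ on $B$ for some $t \geq \tau$, then $u \leq -t/2$ on $EB$.}

Otherwise take counterexamples $u_j$ with $t_j \rightarrow \infty$. A subsequence of the functions $\max(u_j/t_j, -1)$ converges in $L^1_{\mathrm{loc}}$ to a bounded plurisubharmonic function that equals $-1$ on $B$. Since $\upX$ is parabolic, the limit is $-1$ everywhere. This contradicts Hartogs' lemma.

{\em 3rd step. Conclusion.}
Take $T=2^{k+1} \tau$ and apply the second step $k$ times to translates of $w$. We get $w \leq -1$ on $E^k B$, so $E^k$ has at most $C_E \, 2^{nk}$ elements. If $E$ is the ball of radius $s$ in a word metric, this shows that the exponential growth rate of $\Gamma$ is at most $2^{n/s}$. As $s$ is arbitrary, $\Gamma$ has subexponential growth, so it is amenable.
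\end{proof}

\section{Proofs of the main results}

The dimension of the image of the Albanese map cannot decrease under a finite \'etale cover. So every compact K\"ahler manifold has a finite \'etale cover $X$ such that
\begin{equation} \label{eqmax}
\text{all the finite \'etale covers of $X$ have the same Albanese dimension.}
\end{equation}
We denote by $\alpha: X \rightarrow A$ the Albanese map and set $\Gamma=\pi_1(X)$. For a map $Z \rightarrow X$ we write $K_Z$ for the image of $\pi_1(Z)$ in $\Gamma$.

\begin{lemma} \label{lemfab}
Suppose that $X$ satisfies \eqref{eqmax} and that $\Gamma$ is amenable. Then there is a countable union $\mathcal B$ of proper analytic subsets of $X$ with the following property. If $g: Z \rightarrow X$ is a holomorphic map from a compact K\"ahler manifold such that $\alpha \circ g$ is constant and $g(Z) \not\subset \mathcal B$, then $K_Z$ is FAb.
\end{lemma}

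\begin{proof}
{\em 1st step. Reduction to the fibre of a fibration.}
The cycle space of $X$ has countably many irreducible components, and they are compact. We stratify them so that, over each stratum parametrising irreducible subvarieties, the universal family has a simultaneous desingularisation. We put into $\mathcal B$ the closures of the images of those families that do not dominate $X$.

A desingularisation $Z'$ of $g(Z)$ is then a fibre of a smooth proper family that dominates $X$. The fundamental group of the total space has an image $\Gamma'$ of finite index in $\Gamma$, and $N=K_{Z'}$ is a finitely generated normal subgroup of $\Gamma'$. Moreover $K_Z$ has finite index in $N$.

There are only countably many such pairs $(\Gamma', N)$. Let $X' \rightarrow X$ be the cover defined by $\Gamma'$. After enlarging $\mathcal B$, the lift of $Z'$ to $X'$ maps into a smooth general fibre $F$ of the $\Gamma'/N$-reduction. The group $K_F$ is normal in $\Gamma'$ and contains $N$ with finite index. So it is enough to show that $K_F$ is FAb.

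By \eqref{eqmax} we can also suppose that, on every finite \'etale cover of $X$ and outside the preimage of $\mathcal B$, the differentials of $\alpha$ and of the Albanese map of the cover have the same kernel. Then the latter map contracts the lifts of $Z$. Since $K_Z$ has finite index in $K_F$, we obtain:
\begin{equation} \label{eqzero}
\text{if $\Gamma'' \subset \Gamma'$ has finite index, then $K_F \cap \Gamma''$ maps to zero in $H_1(\Gamma'', \Q)$.}
\end{equation}

{\em 2nd step. Finite monodromy.}
Suppose that $K_F$ is not FAb. Then it has a characteristic subgroup $K^0$ of finite index such that $L=H^1(K^0, \Q) \neq 0$. The group $\Gamma'$ acts on $L$ by conjugation, and we claim that the image is finite.

Let $X^0 \subset X'$ be a Zariski open set on which the $\Gamma'/N$-reduction is smooth and proper. In $\upX/K^0$, the components of the preimages of its fibres are compact. The first cohomology of the component through a point defines a $\Gamma'/K^0$-equivariant variation of Hodge structure, which descends to $X^0$. It is integral, it is polarised over $\R$ by the K\"ahler class, and it contains $L$ as a local subsystem.

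By the theorem of Deligne and Schmid (\cite[\S 7]{Sch73}, \cite[\S 1]{Del87}), such a complex local system is semisimple and its summands of rank one are unitary. The same holds on finite \'etale covers. The image of $\Gamma'$ in $\operatorname{GL}(L)$ is amenable, so a subgroup of finite index is triangularisable over $\C$. This subgroup therefore acts by a sum of unitary characters. Since it preserves a lattice, it is finite, and the claim follows.

{\em 3rd step. Conclusion.}
Let $\Gamma'' \subset \Gamma'$ be the kernel of the action on $L$, and $X'' \rightarrow X'$ the corresponding finite cover. The group $K''=K_F \cap \Gamma''$ contains $K^0$ and acts trivially on $L$, so $H^1(K'', \Q)=L$. If $F'' \subset X''$ is a component of the preimage of $F$, then $K_{F''}=K''$. Thus $L$ embeds in $H^1(F'', \Q)$ as a space of monodromy invariant classes. By the global invariant cycle theorem \cite[Thm.4.1.1]{Del71}, which also holds for compact K\"ahler manifolds, these classes are restrictions of classes in $H^1(X'', \Q)$. This contradicts \eqref{eqzero}.
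\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfibre}]
We can suppose that \eqref{eqmax} holds. We prove by induction on $\dim Z$ that no manifold $Z$ as in Lemma \ref{lemfab} is $L^2$-acyclic with respect to $\Gamma$. This is clear if $K_Z$ is finite, in particular if $Z$ is a point.

Otherwise $K_Z$ is infinite, amenable and FAb. Lemma \ref{lemfibration} gives an almost holomorphic fibration $f: Z \dashrightarrow B$ with $\dim B \geq 1$. A very general fibre $F$ is not contained in $g^{-1}(\mathcal B)$, so by induction it is not $L^2$-acyclic. By Proposition \ref{propcritical} the manifold $Z$ is not $L^2$-acyclic either.

This applies to the components of a very general fibre of $\alpha$. Since the property is topological, it holds for the general fibre.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We replace $X$ by the finite \'etale cover of Theorem \ref{thmfibre}. Let $p: V \rightarrow A$ be the universal cover of the Albanese torus, and $K$ the kernel of the surjection $\Gamma \rightarrow \pi_1(A)$. A finitely generated group that is an extension of $\Z^k$ by a finite group is almost abelian. So we only have to exclude that $K$ is infinite.

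Consider the constructible complex $\sP=R\alpha_* \sU$. We have $X \times_A V=\upX/K$, so by proper base change
$$
H^*_c(V, p^* \sP)=H^*_c(\upX/K, \sU).
$$
If $K$ is infinite, this module has dimension zero by Lemma \ref{lemamenable}. Then $\sP=0$ by Proposition \ref{propmellin}. The stalk of $\sP$ at a point of $A$ is the cohomology of the fibre with values in $\sU$. Hence the components of the general fibre of $\alpha$ are $L^2$-acyclic, which contradicts Theorem \ref{thmfibre}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmparabolic}]
The group $\pi_1(X)$ is amenable by Lemma \ref{lemparabolic}, so Theorem \ref{thmmain} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coraspherical}]
By Theorem \ref{thmmain} a finite \'etale cover has the homotopy type of a torus. A compact K\"ahler manifold with this property is a complex torus \cite{BC06}. The second statement follows from the first one and Lemma \ref{lemparabolic}.
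\end{proof}

\begin{remarks} \label{remfinal}
Each hypothesis of Theorem \ref{thmmain} is needed. Ball quotients show this for amenability. The Iwasawa manifold is covered by $\C^3$ and has a nilpotent fundamental group that is not almost abelian, but it is not K\"ahler. Finally there are projective manifolds whose fundamental group is nilpotent and not almost abelian \cite{Cam95}, so the Betti numbers have to be finite.

The geometric part of the conjecture of Claudon and H\"oring does not extend to our setting. Corr\^ea, Koll\'ar, Schreieder and Wang \cite{CKSW26} construct a projective manifold with a map to an elliptic curve that is a homotopy fibre bundle with simply connected fibres, but is not smooth. Its universal cover is proper over $\C$ with connected fibres, so it is parabolic, and it has finite Betti numbers. By \cite[Thm.1.5]{CH13} it has no K\"ahler compactification.

We do not know whether Theorem \ref{thmparabolic} remains true without the assumption on the Betti numbers.
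\end{remarks}

\begin{thebibliography}{CKSW26}

\bibitem[BC06]{BC06} O.~Baues and V.~Cort\'es, Aspherical K\"ahler manifolds with solvable fundamental group, \emph{Geom. Dedicata} 122 (2006).

\bibitem[Cam94]{Cam94} F.~Campana, Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes, \emph{Bull. Soc. Math. France} 122 (1994).

\bibitem[Cam95]{Cam95} F.~Campana, Remarques sur les groupes de K\"ahler nilpotents, \emph{Ann. Sci. \'Ecole Norm. Sup.} 28 (1995).

\bibitem[CG86]{CG86} J.~Cheeger and M.~Gromov, $L_2$-cohomology and group cohomology, \emph{Topology} 25 (1986).

\bibitem[CY80]{CY80} S.-Y.~Cheng and S.-T.~Yau, On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation, \emph{Comm. Pure Appl. Math.} 33 (1980).

\bibitem[CH13]{CH13} B.~Claudon and A.~H\"oring, Compact K\"ahler manifolds with compactifiable universal cover, with an appendix by F.~Campana, \emph{Bull. Soc. Math. France} 141 (2013), arXiv:1205.1415.

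\bibitem[CHK13]{CHK13} B.~Claudon, A.~H\"oring and J.~Koll\'ar, Algebraic varieties with quasi-projective universal cover, \emph{J. Reine Angew. Math.} 679 (2013).

\bibitem[CKSW26]{CKSW26} M.~Corr\^ea, J.~Koll\'ar, S.~Schreieder and B.~Wang, Invisible singularities in complex algebraic geometry, arXiv:2608.10973.

\bibitem[Del71]{Del71} P.~Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} 40 (1971).

\bibitem[Del87]{Del87} P.~Deligne, Un th\'eor\`eme de finitude pour la monodromie, in \emph{Discrete groups in geometry and analysis}, Progr. Math. 67, Birkh\"auser, 1987.

\bibitem[Dlz10]{Dlz10} T.~Delzant, L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes, \emph{Math. Ann.} 348 (2010).

\bibitem[Dem93]{Dem93} J.-P.~Demailly, A numerical criterion for very ample line bundles, \emph{J. Differential Geom.} 37 (1993).

\bibitem[GL87]{GL87} M.~Green and R.~Lazarsfeld, Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville, \emph{Invent. Math.} 90 (1987).

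\bibitem[GH79]{GH79} P.~Griffiths and J.~Harris, Algebraic geometry and local differential geometry, \emph{Ann. Sci. \'Ecole Norm. Sup.} 12 (1979).

\bibitem[KS90]{KS90} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem[Kol93]{Kol93} J.~Koll\'ar, Shafarevich maps and plurigenera of algebraic varieties, \emph{Invent. Math.} 113 (1993).

\bibitem[KP12]{KP12} J.~Koll\'ar and J.~Pardon, Algebraic varieties with semialgebraic universal cover, \emph{J. Topol.} 5 (2012).

\bibitem[KoS97]{KoS97} N.~Korevaar and R.~Schoen, Global existence theorems for harmonic maps to non-locally compact spaces, \emph{Comm. Anal. Geom.} 5 (1997).

\bibitem[LMW21]{LMW21} Y.~Liu, L.~Maxim and B.~Wang, Aspherical manifolds, Mellin transformation and a question of Bobadilla--Koll\'ar, \emph{J. Reine Angew. Math.} 781 (2021), arXiv:2006.09295.

\bibitem[L\"u02]{Lu02} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

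\bibitem[Mok95]{Mok95} N.~Mok, Harmonic forms with values in locally constant Hilbert bundles, \emph{J. Fourier Anal. Appl.}, Kahane special issue (1995).

\bibitem[OAI26]{OAI26} OpenAI, The abelianity conjecture for special compact K\"ahler manifolds, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Sch73]{Sch73} W.~Schmid, Variation of Hodge structure: the singularities of the period mapping, \emph{Invent. Math.} 22 (1973).

\end{thebibliography}

\end{document}
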